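\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{parag}[subsection]{}
\numberwithin{equation}{subsection}
\newcommand{\op}{\operatorname}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ox}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\tX}{\widetilde X}
\newcommand{\git}{/\!/}

\title{Cohomology Vanishing for Quiver Varieties in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

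\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Nakajima quiver variety with generic stability parameter, and let $L$ be the line bundle attached to a character in the closure of the stability chamber. Over the complex numbers, $L$ has no higher cohomology. We prove the same in every characteristic, for every quiver, dimension vector and framing, and hence over any commutative ring. It follows that the ring of functions on $X$ is Gorenstein and that its formation commutes with base change. The proof uses neither a Frobenius splitting nor a lifting. We show that the Hochschild homology of $X$ vanishes in negative degrees, by comparing it with that of an Azumaya algebra of differential operators which degenerates to the Frobenius direct image of the structure sheaf.
\end{abstract}

\tableofcontents

\section{Introduction}

\begin{parag}
This article concerns the coherent cohomology of Nakajima's quiver varieties \cite{Nak} in positive characteristic. Over $\mathbb C$, a quiver variety with generic stability parameter is a projective resolution of an affine variety and has trivial canonical bundle. Its nef line bundles therefore have no higher cohomology, by the theorems of Grauert--Riemenschneider and Kawamata--Viehweg. Both theorems fail in characteristic $p$. The substitute of Deligne, Illusie and Raynaud \cite{DI} requires an ample line bundle and dimension at most $p$. In particular, it says nothing about the structure sheaf.

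The vanishing for the structure sheaf is nevertheless a basic input in the quantization of symplectic resolutions in characteristic $p$ (\cite{BK}, \cite{Kal}, \cite{BL}). For a general quiver variety it is obtained by spreading out from characteristic zero, and so only for $p$ beyond an unspecified bound that depends on the variety. We remove this restriction.
\end{parag}

\begin{parag}
Let $Q$ be a finite quiver, with loops and cycles allowed, whose vertex set is $I\sqcup\{\infty\}$. As in \cite{CB1}, the vertex $\infty$ has dimension one and encodes the framing. Let $v$ be a dimension vector on $I$, $G=\prod_{i\in I}\op{GL}(v_i)$, and $\mu$ the moment map on the space of representations of the double of $Q$. We call $\theta\in\Z^I$ \emph{generic} if $\theta\cdot u\neq0$ for all dimension vectors $0\ne u\le v$. We say that $\chi\in\Z^I$ lies in the \emph{closed chamber} of $\theta$ if $(\theta\cdot u)(\chi\cdot u)\ge0$ for all these $u$; for instance $\chi=0$ does. The quiver variety $X_0=\mu^{-1}(0)^{\theta}/G$ is defined over any base, and $\chi$ gives a line bundle $L_\chi$ on it \eqref{not3}. Our main result is the following.
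\end{parag}

\begin{theorem}[\ref{main} and \ref{corZ}]\label{intro1}
Suppose that $\theta$ is generic and that $\chi$ lies in its closed chamber. Then, over any commutative ring,
$$H^i(X_0,L_\chi)=0\qquad\text{for all }i>0,$$
and $H^0(X_0,L_\chi)$ is a free module whose formation commutes with base change.
\end{theorem}

\begin{corollary}[\ref{corGor}]
Over any algebraically closed field, if $X_0$ is nonempty, then $\Gamma(X_0,\Ox)$ is a normal Gorenstein domain and $X_0\to\op{Spec}\Gamma(X_0,\Ox)$ is a rational resolution.
\end{corollary}

\begin{parag}
Special cases have been proved by Frobenius splitting. For cotangent bundles of flag varieties of type $A$, see Mehta and van der Kallen \cite{MvK}, Kumar, Lauritzen and Thomsen \cite{KLT} and Tange \cite{Tan}. For Hilbert schemes of points, with restrictions on $p$, see Kumar and Thomsen \cite{KT} and (\cite{BrK} Chapter 7). Theorem \ref{intro1} also covers the Jordan quiver with framing of any rank, the finite and affine quivers of types $D$ and $E$ at their bad primes, and all wild quivers.
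\end{parag}

\begin{parag}
Here is the plan of the proof. In section 3 we recall the groups $\HH^i(X,L)$, the Hochschild homology of $X$ in degree $-i$ with coefficients in $L$. They are Morita invariant and contain $H^i(X,L)$ as a direct summand. We prove the stronger statement
$$\HH^i(X_0,L_\chi)=0\qquad\text{for all }i>0.$$
In section 4 we reduce local questions to other quiver varieties. This is a weak form, valid in every characteristic, of the local description of Nakajima \cite{Nak} and Crawley-Boevey \cite{CB2}.
\end{parag}

\begin{parag}
In section 5 we take up the quantum Hamiltonian reduction of Bezrukavnikov, Finkelberg and Ginzburg \cite{BFG}, in a version with two parameters $t$ and $h$. At $h=0$ it is the Frobenius direct image of the structure sheaf of a one-parameter deformation of $X_0$. At $h=1$ it is an Azumaya algebra. Using the Steinberg module and good filtrations, we split this algebra \'etale locally over the affine quotient, near the image of the $G$-fixed points. The splitting is canonical enough to identify Hochschild homology equivariantly. For Azumaya algebras on affine schemes, such an identification is due to Corti\~nas and Weibel \cite{CW}.
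\end{parag}

\begin{parag}
In section 6 we compare the two specializations. The comparison shows that vanishing for $L^p$ implies vanishing for $L$. Descending induction of this kind goes back to Andersen's and Haboush's proofs of Kempf's theorem (\cite{Jan} II.4.5) and is also the mechanism of \cite{DI}. It gives nothing for $L=\Ox$. For this case we use the parameter $t$, which enters the center through the Artin--Schreier polynomial $t^p-t$, as in Kaledin's quantization of twistor deformations \cite{Kal}. If $M$ is the top nonzero Hochschild group of the deformation and lies in positive degree, we obtain a degeneration of $M^{\oplus p}$ to a quotient of $F_*M$. Counting equivariant homomorphisms shows that this is impossible \eqref{count}.
\end{parag}

\section{Notations}

\begin{parag}
Except in \ref{corZ} and \ref{corGor}, we work over an algebraically closed field $k$ of characteristic $p>0$. We write $F$ for the absolute Frobenius. Points of schemes of finite type over $k$ are closed points unless we say otherwise.
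\end{parag}

\begin{parag}\label{not2}
A \emph{quiver datum} is a triple $(Q,v,\theta)$ as in the introduction, with $\theta$ generic. We assume that all $v_i$ are positive and put $v_\infty=1$. Let $V$ be the space of representations of $Q$ with these dimensions. Then $W=V\oplus V^*$ is the space of representations $x=(x_a,x_{a^*})$ of the double quiver. Set $\g=\op{Lie}G$ and $\widehat\g=\g\oplus\mathfrak{gl}(v_\infty)$, and define
$$\omega(x,x')=\sum_a\op{tr}(x_ax'_{a^*})-\op{tr}(x_{a^*}x'_a),\qquad \mu(x)=\sum_a[x_a,x_{a^*}]\in\widehat\g .$$
The map $\mu$ takes values in the subspace of total trace zero, which the trace form identifies with $\g^*$. We regard $\lambda\in k^I$ as the form $\sum\lambda_i\op{tr}$ on $\g$, and $\chi\in\Z^I$ as the character $\prod\det^{\chi_i}$ of $G$.
\end{parag}

\begin{parag}\label{not3}
Let $W^\chi$ be the $\chi$-semistable locus and $R=k[W]^G$. By King's criterion \cite{King}, $W^\theta$ depends only on the signs of the numbers $\theta\cdot u$, and it is contained in $W^\chi$ if $\chi$ lies in the closed chamber. Its points are stable and have trivial scheme-theoretic stabilizer. Thus $W^\theta\to W^\theta/G$ is a $G$-torsor and $\mu$ is smooth on $W^\theta$. For $\lambda\in k^I$, the variety
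$$X_\lambda=(\mu^{-1}(\lambda)\cap W^\theta)/G$$
is smooth and symplectic, and projective over $R$. Local sections of $L_\chi$ are semi-invariant functions of weight $\chi$.
\end{parag}

\begin{parag}\label{not4}
We grade $k[W]$ and $R$ by the degree of polynomials. The corresponding automorphisms are called \emph{dilations}. Let $\Gamma=W^G$ be the group of representations in which the loops act by scalars and the other arrows by zero. It acts on $W$ by translations. This action commutes with $G$, preserves $\mu$ and $W^\theta$, and is normalized by the dilations. The image $\Sigma$ of $W^G$ in $\op{Spec}R$ is closed and irreducible. The map $W^G\to\Sigma$ is bijective, so $\Gamma$ acts transitively on the points of $\Sigma$.
\end{parag}

\section{Hochschild homology}

\begin{parag}\label{defH}
Let $\Lambda$ be a commutative ring, $X$ a quasi-compact separated scheme and $L$ a line bundle on $X$. Let $\cB$ be a quasi-coherent $\Ox_X$-algebra which is also a flat $\Lambda$-algebra. Both $\Ox_X$ and $\Lambda$ map to the center, but $X$ need not be a $\Lambda$-scheme. For an affine open $U$ and $B=\cB(U)$, let $C(B)$ be the Hochschild complex over $\Lambda$, with $B^{\otimes_\Lambda(b+1)}$ in degree $-b$. It is a complex of $\Ox(U)$-modules through the first factor.

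Choose a finite affine covering of $X$. We define $\HH^i(\cB,L)$ as the $i$th cohomology of the total ordered \v Cech complex of
$$U\longmapsto C(\cB(U))\otimes_{\Ox(U)}L(U).$$
It vanishes for large $i$. We omit $L$ when it is trivial. If $X$ is a flat $\Lambda$-scheme and $\cB=\Ox_X$, we write $\HH^i(X,L)$. The base ring $\Lambda$ is $k$ unless another one is indicated.
\end{parag}

\begin{lemma}\label{HH}
\begin{enumerate}
\item The groups $\HH^i(\cB,L)$ do not depend on the covering. If $X$ is a scheme over a ring $S$, they commute with \'etale base change $S\to S_1$.
\item Suppose that $X$ is projective over a noetherian ring $S$, that $\cB$ is coherent, that $\Lambda$ is noetherian, and that each $\cB(U)$ is finite over a finitely generated central $\Lambda$-subalgebra. Then the $\HH^i(\cB,L)$ are finite $S$-modules.
\item For a nonzerodivisor $s\in\Lambda$ there are exact sequences
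$$0\to\HH^i(\cB,L)/s\to\HH^i(\cB/s,L)\to\ker\big(s\mid\HH^{i+1}(\cB,L)\big)\to0,$$
where the middle term is taken over $\Lambda/s$.
\item If $e$ is a global idempotent with $\cB e\cB=\cB$, the inclusion $e\cB e\subset\cB$ induces isomorphisms on $\HH^i(-,L)$. Conjugation by a global unit induces the identity.
\item $H^i(X,L)$ is a direct summand of $\HH^i(X,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard (\cite{Lod} Chapter 1, \cite{WG}), and we recall the arguments. The homology of $C(B)$ is $\op{Tor}^{B^e}(B,B)$, where $B^e=B\otimes_\Lambda B^{op}$.

(1) Let $S\to B$ be central, $S\to S_1$ \'etale and $B_1=B\otimes_SS_1$. By flatness,
$$\op{Tor}^{B^e}(B,B)\otimes_SS_1=\op{Tor}^{B_1^e}\big(B_1,B\otimes_S(S_1\otimes_SS_1)\big).$$
We have $S_1\otimes_SS_1=S_1\times S_2$. An element of $S_1\otimes_\Z S_1$ lifting $(1,0)$ acts by $1$ on $B_1$ and by $0$ on $B\otimes_SS_2$. So the right side is $\op{Tor}^{B_1^e}(B_1,B_1)$. In particular the homology presheaves of $C(\cB(U))$ are quasi-coherent sheaves $\mathcal H_b$. Both assertions follow from the spectral sequence $H^a(X,\mathcal H_b\otimes L)\Rightarrow\HH^{a-b}(\cB,L)$, which has finitely many nonzero columns.

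(2) The ring $B^e$ is noetherian, so $B$ has a resolution by finite free $B^e$-modules. Hence the $\mathcal H_b$ are coherent, and the same spectral sequence applies.

(3) The complex is $\Lambda$-flat and commutes with reduction modulo $s$.

(4) The first assertion is Morita invariance on each affine open. For a unit $u$, the maps
$$(b_0,\dots,b_n)\mapsto(b_0u^{-1},ub_1u^{-1},\dots,ub_ju^{-1},u,b_{j+1},\dots,b_n),\qquad 0\le j\le n,$$
form a homotopy from the identity to conjugation by $u$. It is compatible with restriction.

(5) For commutative $B$ the differential $B\otimes_\Lambda B\to B$ is zero. So the term of degree zero splits off naturally.
\end{proof}

\begin{parag}\label{Leray}
Let $\pi:X\to Y$ be a projective morphism of separated $k$-schemes of finite type, with $X$ flat over a finitely generated $k$-algebra $\Lambda$. By \ref{HH}, the modules $\HH^j(\pi^{-1}U,L)$, for affine opens $U\subset Y$, define coherent sheaves $\cG^j(L)$ on $Y$. For a line bundle $L'$ on $Y$, a finite affine covering of $Y$ gives a spectral sequence
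\begin{equation}\label{ss}
H^a(Y,\cG^j(L)\otimes L')\Longrightarrow\HH^{a+j}(X,L\otimes\pi^*L').
\end{equation}
\end{parag}

\section{Local structure of quiver varieties}

\begin{parag}\label{Luna}
We use Luna's fundamental lemma in the form proved in characteristic $p$ by Bardsley and Richardson \cite{BR}; see \cite{DZ} for its application to quivers. Let $\varphi:Y'\to Y$ be an equivariant morphism of smooth affine varieties with an action of a reductive group $G$. Suppose that $\varphi$ is \'etale at $y'$, that the orbits of $y'$ and $\varphi(y')$ are closed, and that $\varphi$ is an isomorphism between them. Then the image of $y'$ in $Y'\git G$ has an affine neighborhood $\Omega$, \'etale over $Y\git G$, whose inverse image in $Y'$ is identified with $Y\times_{Y\git G}\Omega$.
\end{parag}

\begin{proposition}\label{local}
Let $\chi$ lie in the closed chamber of $\theta$, and let $f$ be a semi-invariant whose weight is a positive multiple of $\chi$. Let $W_f\subset W$ and $X_{\lambda,f}\subset X_\lambda$ be the loci $f\ne0$. Let $x\in\mu^{-1}(\lambda)\cap W_f$ have a closed orbit in $W_f$, and let $H$ be its stabilizer.

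There is a quiver datum with group $H$ whose variety $X_0'$ has the following property. If $\HH^i(X_0')=0$ for all $i>0$, then the $k[W_f]^G$-modules $\HH^i(X_{\lambda,f},L_\chi^l)$ vanish near the image of $x$, for all $i>0$ and $l\in\Z$.
\end{proposition}

\begin{proof}
Adding a nonnegative multiple of $\chi$ to $\theta$ does not change $W^\theta$. So $W^\theta\cap W_f$ is the $\theta$-semistable locus of the affine variety $W_f$, and $X_{\lambda,f}$ is projective over $W_f\git G$.

The representation $x$ is $\chi$-polystable \cite{King}. Write
$$x=\bigoplus_{j\in I'\sqcup\{\infty\}}S_j\otimes k^{m_j},$$
where the $S_j$ are pairwise nonisomorphic and $\chi$-stable, $S_\infty$ is the summand that is nonzero at $\infty$, and $m_\infty=1$. Then $H=\prod_{j\in I'}\op{GL}(m_j)$ as a group scheme. The character $\chi$ is trivial on $H$, and $\theta|_H$ is generic for $m$.

Consider the complex
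$$\widehat\g\xrightarrow{\ \sigma\ }W\xrightarrow{\ \tau\ }\widehat\g,\qquad \sigma(\xi)=[\xi,x],\quad\tau=d_x\mu .$$
It is a direct sum of complexes of the form $C_{ij}\otimes\op{Hom}(k^{m_i},k^{m_j})$, where $H$ acts trivially on $C_{ij}$. Choosing complements inside the $C_{ij}$, we obtain an $H$-stable complement $N$ to $\op{im}\sigma$ in $W$ and an $H$-equivariant projection $q:\widehat\g\to\op{im}\tau$.

The maps $\sigma$ and $\tau$ are adjoint up to sign. Hence $\op{im}\tau$ is the annihilator of $\mathfrak h=\op{Lie}H$ in $\g^*$, and $\omega$ is nondegenerate on
$$E=N\cap\ker\tau=\bigoplus_{i,j} E_{ij}\otimes\op{Hom}(k^{m_i},k^{m_j}).$$
The formula defining $\omega$ pairs $E_{ij}$ perfectly with $E_{ji}$, and it is alternating on $E_{jj}$, also when $p=2$. For $n=\sum_\beta\xi_\beta\otimes n_\beta\in E$, the restriction $\mu(n)|_{\mathfrak h}$ is given by $\sum_{\beta,\gamma}\omega(\xi_\beta,\xi_\gamma)n_\beta n_\gamma$. A choice of symplectic bases therefore identifies $(E,\mu|_{\mathfrak h})$ with the space and moment map of a quiver datum $(Q',m,\theta|_H)$. Let $X_0'$ be its variety.

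Since $N$ is itself a space of quiver representations, $H$ acts freely on $N^\theta$. Define
$$\mathcal X=\big\{(n,s)\in N^\theta\times\A^1:\ \tau n+s\,q\mu(n)=0,\ \ \mu(n)|_{\mathfrak h}=0\big\}/H .$$
It is projective over $Y=N\git H\times\A^1$. The group $k^*$ acts on both by $c(n,s)=(cn,c^{-1}s)$. The fiber $\mathcal X_0$ is $X_0'$. Along this fiber the differential of the equations with respect to $n$ is surjective, so $\mathcal X\to\A^1$ is smooth there.

Remove from $Y$ the image of the nonsmooth locus. Then remove the supports of the sheaves $\cG^i(\Ox)$, $i>0$, formed over $\Lambda=k[s]$ as in \ref{Leray}. The remaining open set is $k^*$-stable. If $\HH^{>0}(X_0')=0$, it contains the locus $s=0$, by \ref{HH} (3) and Nakayama's lemma. It then contains $(0,1)$, whose orbit has $(0,0)$ in its closure. By \ref{HH} (3) again, $\HH^{>0}(\mathcal X_1)$ vanishes near $0\in N\git H$.

Finally, apply \ref{Luna} to $G\times^HN\to W$, $[g,n]\mapsto g(x+n)$, restricted over $W_f$. We obtain a neighborhood $\Omega$ of $0$ in $N\git H$. We have $\mu(x+n)-\lambda=\tau n+\mu(n)$, and semi-invariants commute with flat base change on the quotient. Therefore
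$$\mathcal X_1|_\Omega\simeq X_{\lambda,f}\times_{W_f\git G}\Omega .$$
The line bundle $L_\chi$ is trivial on this scheme, because $\chi|_H$ is trivial. We conclude by \ref{HH} (1).
\end{proof}

\section{The Azumaya algebra of reduced differential operators}

\begin{parag}\label{twistor}
In this section, $I$ is nonempty and $\theta$ is primitive, so that its image in $\g^*$ is nonzero. Let $Z\subset W^\theta\times\op{Spec}k[t]$ be defined by $\mu=t\theta$, and let $\tX=Z/G$. The scheme $\tX$ is smooth over $k[t]$, with fibers $X_0$ and $X_\theta$ at $t=0$ and $t=1$. It is closed in $W^\theta/G$, hence projective over $R$. We give $t$ degree $2$. The Hochschild homology of $\tX$ is always taken over $k[t]$. That of its subscheme $\tX_r$, defined by $t^r=0$, is taken over $k[t]/t^r$.
\end{parag}

\begin{parag}\label{Weyl}
Let $x_i,y_i$ be dual linear coordinates on $V$ and $V^*$. Let $D$ be the Weyl algebra over $k[h]$, with relations $[x_i,x_j]=[y_i,y_j]=0$ and $[y_i,x_j]=h^2\delta_{ij}$. We give $x_i,y_i,h$ degree one. The linear vector fields define $\Phi:\g\to D$, with
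$$[\Phi(\xi),b]=h^2\,\xi\cdot b,\qquad\Phi(\xi)\equiv\mu_\xi\pmod h .$$
Here $\mu_\xi=\langle\mu,\xi\rangle$, and the sign of the $y_i$ is chosen to make the congruence hold.

There is a $p$-linear ring homomorphism $\psi$ from $k[W][t]$ to the center of $D[t]$, given by
$$\psi(x_i)=x_i^p,\qquad\psi(y_i)=y_i^p,\qquad\psi(t)=t^p-h^{2p-2}t .$$
It multiplies degrees by $p$ and reduces to $F$ modulo $h$. Through $\psi$, the algebra $D[t]$ is finite free over $k[W][t][h]$. \emph{All module structures over $k[W]$ or $R$ on objects built from $D$ are taken through $\psi$.}

The $p$-curvature formula (\cite{BMR} 1.3) gives $\Phi(\xi)^p-h^{2p-2}\Phi(\xi^{[p]})=\psi(\mu_\xi)$. Put $\Phi_t=\Phi-t\theta$. Since $\theta(\xi^{[p]})=\theta(\xi)^p$, we get
\begin{equation}\label{pcurv}
\Phi_t(\xi)^p-h^{2p-2}\Phi_t(\xi^{[p]})=\psi\big(\mu_\xi-t\theta(\xi)\big).
\end{equation}
The group $\Gamma$ acts on $D$ by translating the generators. This action commutes with $G$ and $\psi$, and it fixes $\Phi(\g)$.
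\end{parag}

\begin{parag}\label{defD}
By \eqref{pcurv}, the module $D[t]/D[t]\Phi_t(\g)$ defines a coherent sheaf $\cN$ on $Z\times\A^1_h$. The group $G$ acts on it, and the Frobenius kernel $G_1$ acts linearly over the structure sheaf. For a finite-dimensional $G$-module $U$, the sheaf $(\cN\otimes U)^{G_1}$ descends along $Z\to\tX$ to a coherent sheaf
$$\cP_U=(\cN\otimes U)^G\qquad\text{on }\tX\times\A^1_h.$$
Multiplication in $D[t]$ makes $\cD=\cP_k$ an algebra and $\cP_U$ a right $\cD$-module. We put $\cD^U=\mathcal End_\cD(\cP_U)$. Left multiplication defines a homomorphism from $(D\otimes\op{End}U)^G$ to the global sections of $\cD^U$. Translations and dilations act on all these objects. The next proposition adapts the construction of \cite{BFG} to our parameters.
\end{parag}

\begin{proposition}\label{quant}
The sheaves $\cP_U$ are locally free on $\tX\times\A^1_h$, and their formation commutes with passage to fibers. The algebra $\cD$ is flat over $k[t,h]$ and $\cD/h=F_*\Ox_{\tX}$. The $\cD$-module $\cP_U$ is locally free of rank $\dim U$.
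\end{proposition}

\begin{proof}
A nonempty closed subset of $\tX\times\A^1_h$ that is stable under dilations meets $h=0$. Indeed, its image in $\op{Spec}R[h]$ is closed and so contains the origin. It therefore suffices to check open, invariant conditions along $h=0$.

The Chevalley--Eilenberg complex $D[t]\otimes\bigwedge^\bullet\g$ of $\Phi_t$, with the bracket multiplied by $h^2$, is $h$-torsion free. Over $W^\theta$ its homology in degree zero is $\cN$. Its reduction modulo $h$ is the Koszul complex of the regular sequence $\mu-t\theta$. Hence $\cN$ is $h$-torsion free and $\cN/h=F_*\Ox_Z$. As $Z$ is smooth, $\cN$ is locally free along $h=0$, and thus everywhere.

The group $G_1$ acts freely on $Z$, so the fibers of $F_*\Ox_Z$ are projective $G_1$-modules. Projectivity is an open condition, so all fibers of $\cN$ are projective. Consequently $(\cN\otimes U)^{G_1}$ is locally free and commutes with base change. In particular $\cP_U/h=F_*\mathcal U$, where $\mathcal U$ is the vector bundle on $\tX$ associated with $U$.

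The algebra $\cD$ is $h$-torsion free, and $\cD/h$ is flat over $k[t]$. Moreover $\cD[h^{-1}]$ is flat over $k[\psi(t),h^{\pm1}]$, hence over the \'etale extension $k[t,h^{\pm1}]$. This proves flatness over $k[t,h]$. Finally, lifts of a local basis of $\mathcal U$ form a $\cD$-basis of $\cP_U$ near $h=0$. The first paragraph gives the last assertion everywhere.
\end{proof}

\begin{parag}\label{fibers}
Fix $r\ge1$. For $a=0,\dots,p-1$, let $\Lambda_a=k[t]/(t-a)^r$ and $\cD_a=\cD/(h-1,(t-a)^r)$. Define $\cD^U_a$ in the same way. Then
\begin{equation}\label{AS}
\cD/\big(h-1,\psi(t)^r\big)=\prod_{a=0}^{p-1}\cD_a .
\end{equation}
Each $\cD_a$ is locally free on $\tX_r$, and $\psi$ induces a ring isomorphism $k[t]/t^r\simeq\Lambda_a$. The Hochschild homology of $\cD_a$ is taken over $\Lambda_a$.

Put $D_1=D/(h-1)$. Its fiber at a point $z\in W$ is a matrix algebra $\op{End}T_z$, with $\dim T_z=p^{\dim V}$. If $\mu(z)=0$, then $\Phi$ makes $T_z$ a restricted $\g$-module.

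Suppose that moreover $z\in W^\theta$. Let $T_z^a$ be the common kernel of the operators $\Phi(\xi)-a\theta(\xi)$. The fiber of $\cN/(h-1,t-a)$ at $z$ is $\op{Hom}(T_z^a,T_z)$, and $\g$ acts on it through $\Phi-a\theta$ on the target. Taking invariants, we find the fibers
\begin{equation}\label{fib}
\cD_a(z)=\op{End}T_z^a,\qquad \cD_a^{U\otimes\theta^a}(z)=\op{End}\big((T_z\otimes U)^\g\big).
\end{equation}
Thus these sheaves are Azumaya algebras on $\tX_r$.
\end{parag}

\subsection*{A splitting near the fixed points}

\begin{parag}\label{Stein}
Let $St$ be the Steinberg module of $G$. It is simple and projective over $G_1$ (\cite{Jan} II.3.18 and II.10.2). From now on $U=St\otimes St^*$. This is a projective $G_1$-module with $\dim U^\g=1$. Set
$$\mathsf A=(D_1\otimes\op{End}U)^G .$$
It is a finite $R$-algebra, being a module of covariants. Since $\op{End}(U\otimes\theta^a)=\op{End}U$, it maps to the global sections of every $\cD_a^{U\otimes\theta^a}$.

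At the origin we may take $T_0=k[V]/(x_i^p)$. This is a graded $G$-module on which $\g$ acts through $\Phi$. Let
$$\mathsf A_0=\op{End}_G(T_0\otimes U),$$
and let $\epsilon\in\mathsf A_0$ be the projector onto the summand $k\otimes U$ given by the grading of $T_0$. For $w\in W^G$, translation identifies the fibers of $D_1$ at $w$ and at $0$. We obtain homomorphisms $\op{ev}_w:\mathsf A\to\mathsf A_0$, which are permuted by $\Gamma$.
\end{parag}

\begin{lemma}\label{surj}
The homomorphisms $\op{ev}_w$ are surjective.
\end{lemma}

\begin{proof}
We may suppose that $w=0$. We use the following facts.
\begin{itemize}
\item Modules with a good filtration have no higher $G$-cohomology and are stable under tensor products (\cite{Jan} II.4.16 and II.4.21).
\item If $M$ has a good filtration, so does $St\otimes M^{(1)}$, where $M^{(1)}$ is the Frobenius twist (\cite{Jan} II.3.19). The module $St^*$ is a twist of $St$ by a character.
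\item The symmetric powers $S^lW^*$ have good filtrations \cite{Don}. Hence so does $D_1$, whose associated graded ring is $k[W]$.
\end{itemize}
Let $B=D_1\otimes\op{End}U$. We claim that, for every $M$ with a good filtration,
\begin{equation}\label{gfd}
H^i\big(G,\,B\otimes(\textstyle\bigwedge^jW^*\otimes M)^{(1)}\big)=0\qquad\text{for }i\ge\max(j,1).
\end{equation}
For $j=0$ this follows from the facts above, since $St$ is a tensor factor of $\op{End}U$. For $j\ge1$ it follows by induction from the exact Koszul complex
$$0\to\textstyle\bigwedge^jW^*\to\bigwedge^{j-1}W^*\otimes S^1W^*\to\dots\to S^jW^*\to0 .$$
Now $B$ is free over $\psi(k[W])$. Its fiber at $0$ therefore has a finite left resolution with terms $B\otimes(\bigwedge^jW^*)^{(1)}$. By \eqref{gfd}, the $j$th term has vanishing $H^j$ for all $j\ge1$. So every invariant of the fiber lifts to $B^G$.
\end{proof}

\begin{definition}
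Let $R\to R_1$ be \'etale and $\mathsf A_1=\mathsf A\otimes_RR_1$. A point $y$ of $\op{Spec}R_1$ above $\Sigma$ determines a point $w\in W^G$, and $\op{ev}_w$ extends to $\op{ev}_y:\mathsf A_1\to\mathsf A_0$. An idempotent $e\in\mathsf A_1$ is \emph{admissible} if $\op{ev}_y(e)$ is conjugate to $\epsilon$ for every such $y$, and if the image of $e$ in each Azumaya algebra $\cD_a^{U\otimes\theta^a}\otimes_RR_1$ has rank one everywhere.
\end{definition}

\begin{lemma}\label{idem}
Every point of $\Sigma$ has an \'etale neighborhood carrying an admissible idempotent. Two admissible idempotents of $\mathsf A_1$ are conjugate in a Zariski neighborhood of each point above $\Sigma$. The group $\Gamma$ preserves admissibility.
\end{lemma}

\begin{proof}
The last assertion follows from the definitions. Fix $y$ and $w$ as above. The point $w$ is the only closed orbit in the fiber of $W_1=W\times_{\op{Spec}R}\op{Spec}R_1$ over $y$.

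Suppose that $u\in\mathsf A_1$ has invertible image under $\op{ev}_y$. The locus in $W_1$ where $u$ is not invertible is closed and $G$-stable, and it avoids $w$. Its image in $\op{Spec}R_1$ is therefore closed and avoids $y$. So $u$ is a unit near $y$.

Let $e$ and $e'$ be admissible. By \ref{surj} and the previous paragraph, we may conjugate $e'$ near $y$ so that $\op{ev}_y(e)=\op{ev}_y(e')$. Then $e'e+(1-e')(1-e)$ is a unit near $y$, and it conjugates $e$ to $e'$.

Idempotents lift along surjections of finite algebras over a henselian local ring. By \ref{surj}, after refining the \'etale neighborhood, there is an idempotent $e$ with $\op{ev}_y(e)=\epsilon$. The element $\op{ev}_{y'}(e)$ depends algebraically on the point of $W^G\times_{\op{Spec}R}\op{Spec}R_1$ above $y'$. The formula of the preceding paragraph shows that the conjugacy class of $\epsilon$ is open among the idempotents of $\mathsf A_0$. So the first condition of admissibility holds near $y$.

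It remains to compute the rank. Let $z\in\mu^{-1}(0)\cap W^\theta$ lie over $y$. The closure $C$ of its orbit is irreducible, lies in $\mu^{-1}(0)$ and in the fiber over $y$, and contains $w$. Let $\g$ act on the vector bundle $D_1|_C\otimes U$ by $\Phi(\xi)\otimes1+1\otimes\xi$, where $\Phi(\xi)$ acts by left multiplication. This action is restricted and commutes with $e$. Its fibers are projective, because $U$ is. Hence the $\g$-invariants form a vector bundle with fibers $T_{z'}^*\otimes(T_{z'}\otimes U)^\g$, on which $e$ has constant rank. Comparing $z$ with $w$ gives
$$\op{rank}\big(e\mid(T_z\otimes U)^\g\big)=\op{rank}\big(\epsilon\mid(T_0\otimes U)^\g\big)=\dim U^\g=1 .$$
By \eqref{fib}, $e$ has rank one along the fiber of $\tX_r$ over $y$. By properness, the same holds over a neighborhood of $y$.
\end{proof}

\begin{proposition}\label{Morita}
Let $0\le a<p$ and $i\in\Z$.
\begin{enumerate}
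\item For a line bundle $L$ on $\tX_r$, the $R$-modules $\HH^i(\cD_a,L)$ and $\HH^i(\tX_r,L)$ become isomorphic on an \'etale neighborhood of the origin.
\item Let $J\subset R$ be a $\Gamma$-stable ideal whose zero set lies in $\Sigma$. There is a $\Gamma$-equivariant isomorphism of $R$-modules $\HH^i(\cD_a)/J\simeq\HH^i(\tX_r)/J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cB=\cD_a^{U\otimes\theta^a}$. By \ref{quant}, both $\cD_a$ and $\cB$ are full corners of $\cD_a^{k\oplus(U\otimes\theta^a)}$. Hence \ref{HH} (4) identifies their Hochschild groups, $\Gamma$-equivariantly when $L$ is trivial.

Let $e$ be admissible over $R_1$. Then $e(\cB\otimes_RR_1)e$ is the structure sheaf of $\tX_r\otimes_RR_1$. By \ref{HH} (1) and (4), we obtain an $R_1$-linear isomorphism
$$\iota_e:\HH^i(\tX_r,L)\otimes_RR_1\xrightarrow{\ \sim\ }\HH^i(\cB,L)\otimes_RR_1 .$$
This proves (1). Conjugate idempotents give the same isomorphism, by \ref{HH} (4). By \ref{idem}, the reductions of the $\iota_e$ modulo $J$ therefore agree on overlaps, and they descend to $R/J$. The resulting isomorphism is equivariant because $\Gamma$ preserves admissibility.
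\end{proof}

\section{The vanishing theorem}

\begin{lemma}\label{count}
Let $M$ be a finite $\Gamma$-equivariant $R$-module supported on $\Sigma$. Let $\mathsf M$ be a finite $\Gamma$-equivariant $R[h]$-module, where $\Gamma$ fixes $h$. Suppose that $\mathsf M/h\simeq F_*M$ equivariantly, and that there is an equivariant $R[h]$-linear map
$$\Theta:\mathsf M\to M^{\oplus p}[h^{\pm1}]$$
which is surjective after inverting $h$. Then $M=0$.
\end{lemma}

\begin{proof}
Let $\eta$ be the generic point of $\Sigma$, $O=R_\eta$, and $\kappa$ the residue field of $O$. Since $\Gamma$ is transitive on $\Sigma$, we have $\kappa^\Gamma=k$. In a $\kappa$-vector space with a semilinear action of $\Gamma$, invariant vectors that are independent over $k$ are therefore independent over $\kappa$. Filtering by powers of the maximal ideal, we get $\dim_kN^\Gamma\le\ell(N)$ for every equivariant $O$-module $N$ of finite length $\ell(N)$. For such an $N$, put
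$$\phi(N)=\dim_k\op{Hom}_R(M,N)^\Gamma,\qquad F^!N=\op{Hom}_O(F_*O,N).$$

We first prove that
\begin{equation}\label{growth}
p\,\phi(N)\le\phi(F^!N).
\end{equation}
Let $K=\op{Hom}_R(M^{\oplus p},N)^\Gamma$, which has dimension $p\,\phi(N)$, and let
$$K^+=\{\varphi\in K[h^{\pm1}]:\ \varphi\Theta(\mathsf M)\subset N[h]\}.$$
By finite generation, $h^cM^{\oplus p}[h]\subset\Theta(\mathsf M)\subset h^{-c}M^{\oplus p}[h]$ for some $c$. Then $h^cK[h]\subset K^+\subset h^{-c}K[h]$, so $K^+$ is free of rank $p\,\phi(N)$ over $k[h]$. Reducing $\varphi\Theta$ modulo $h$ gives an injection
$$K^+/hK^+\hookrightarrow\op{Hom}_R(F_*M,N)^\Gamma=\op{Hom}_R(M,F^!N)^\Gamma .$$
The last identification is semilinear, which does not affect dimensions because $k$ is perfect. This proves \eqref{growth}.

On the other hand, adjunction gives
$$F^n_*\op{Hom}_O\big(M_\eta,(F^!)^nN\big)=\op{Hom}_O(F^n_*M_\eta,N).$$
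The right side has length at most $\ell(F^n_*M_\eta)\,\ell(N)$, and $F_*^n$ multiplies all lengths by $[\kappa:\kappa^{p^n}]$. Hence
$$p^n\phi(N)\le\phi\big((F^!)^nN\big)\le\ell(M_\eta)\,\ell(N)\qquad\text{for all }n,$$
and so $\phi(N)=0$. Taking $N=M_\eta$ gives $M_\eta=0$. The support of $M$ is then a proper $\Gamma$-stable closed subset of $\Sigma$, so it is empty.
\end{proof}

\begin{theorem}\label{GR}
For every quiver datum, $\HH^i(X_0)=0$ for all $i>0$.
\end{theorem}

\begin{proof}
We use induction on $\dim G$. If $G$ is trivial, $X_0$ is affine and there is nothing to prove. Otherwise we may take $\theta$ primitive.

Apply \ref{local} with $\chi=0$ and $f=1$. If $x\notin W^G$, its stabilizer has smaller dimension than $G$. By induction, $\HH^{>0}(X_\lambda)$ is therefore supported on the image of $W^G\cap\mu^{-1}(\lambda)$. Since $\mu$ vanishes on $W^G$, we obtain
\begin{equation}\label{supp}
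\op{Supp}\HH^{>0}(X_0)\subset\Sigma,\qquad\HH^{>0}(X_\theta)=0 .
\end{equation}

Suppose that the theorem fails, and let $i>0$ be maximal with $\HH^i(X_0)\ne0$. The groups $\HH^j(\tX)$ and $\HH^j(\cD)$, the latter taken over $k[t,h]$, are graded. By \ref{HH} (2), they are finite over $R$ and $R[h]$ respectively. By \ref{HH} (3), \ref{quant} and the graded Nakayama lemma, they vanish for $j>i$. Put
$$M=\HH^i(\tX),\qquad\mathsf M=\HH^i(\cD).$$
Then $M/t=\HH^i(X_0)\neq0$ and $\mathsf M/h=F_*M$. By \eqref{supp}, $M/(t-1)=0$. As $M$ is graded and finite, $t^rM=0$ for some $r$. Thus $M=\HH^i(\tX_r)$, and $M$ has the same support as $M/t$, which lies in $\Sigma$.

Since $i$ is the top degree, \ref{HH} (3) and \eqref{AS} give
$$\mathsf M/\big(h-1,\psi(t)^r\big)=\bigoplus_{a=0}^{p-1}\HH^i(\cD_a).$$
Apply \ref{Morita} (2) with $J=\op{Ann}_RM$. We obtain an $R$-linear, $\Gamma$-equivariant surjection
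$$\vartheta:\mathsf M\to M^{\oplus p}\qquad\text{with }\vartheta(hm)=\vartheta(m).$$

We now homogenize it. For $m\in\mathsf M$ of degree $n$, let $\vartheta(m)_j$ be the component of degree $j$ of $\vartheta(m)$, and set
$$\Theta(m)=\sum_j\vartheta(m)_j\,h^{n-pj}.$$
Because $\psi$ multiplies degrees by $p$, the map $\Theta$ is $R[h]$-linear. Multiplying by powers of $h$, we see that every element of $M^{\oplus p}$ has a homogeneous preimage under $\vartheta$. So $\Theta$ is surjective after inverting $h$.

For $c\in k^*$, let $\delta$ be the dilation by $c^p$. It acts on the part of degree $j$ of $M$ by $c^{pj}$. It acts on the part of degree $n$ of $\mathsf M$ by $\psi(c^n)$. Hence the specialization of $\Theta$ at $h=c$ is $\delta^{-1}\vartheta\delta$. This map is $\Gamma$-equivariant, since dilations normalize $\Gamma$. As $c$ is arbitrary, $\Theta$ is $\Gamma$-equivariant. Lemma \ref{count} now gives $M=0$, a contradiction.
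\end{proof}

\begin{proposition}\label{descent}
Let $\chi\in\Z^I$ and $L=L_\chi$. If $\HH^{>0}(X_0,L^p)=0$, then $\HH^{>0}(X_0,L)=0$.
\end{proposition}

\begin{proof}
We may place ourselves in the setting of \ref{twistor}. The reduction of $\cD/t$ modulo $h$ is $F_*\Ox_{X_0}$, and $F^*L=L^p$. By \ref{HH} (3), $\HH^i(\cD/t,L)/h$ embeds in $\HH^i(X_0,L^p)$. The graded Nakayama lemma gives $\HH^{>0}(\cD/t,L)=0$.

Setting $h=1$, we find $\HH^{>0}(\cD_0,L)=0$, with $r=1$ in \ref{fibers}. By \ref{Morita} (1), the $R$-modules $\HH^i(X_0,L)$, $i>0$, vanish near the origin. They are finite and graded, so they are zero.
\end{proof}

\begin{theorem}\label{main}
Let $\chi$ lie in the closed chamber of $\theta$, and let $\lambda\in k^I$. Then
$$\HH^i(X_\lambda,L_\chi)=0\quad\text{and}\quad H^i(X_\lambda,L_\chi)=0\qquad\text{for all }i>0 .$$
\end{theorem}

\begin{proof}
Suppose first that $\lambda=0$, and put $L=L_\chi$. Consider the projective morphism $\pi:X_0\to Y=W^\chi\git G$. For some $m>0$ we have $L^m=\pi^*L'$, where $L'$ is ample on the projective $R$-scheme $Y$. The affine opens $W_f\git G$ cover $Y$. By \ref{local} and \ref{GR}, the sheaves $\cG^j(L^l)$ of \ref{Leray} vanish for all $j>0$ and all $l$.

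Apply \eqref{ss} to $L^l\otimes\pi^*L'^{\,d}$, with $0\le l<m$. Only the finitely many sheaves $\cG^j(L^l)$ with $-\dim Y<j\le0$ can contribute in positive total degree. By Serre vanishing, $\HH^{>0}(X_0,L^n)=0$ for all large $n$. Taking for $n$ a power of $p$ and applying \ref{descent} repeatedly, we get $\HH^{>0}(X_0,L)=0$.

For arbitrary $\lambda$, consider the smooth graded family over $k[t]$ defined by $\mu=t\lambda$. By \ref{HH} (3) and the graded Nakayama lemma, its Hochschild groups with coefficients in $L$ vanish in positive degrees. The same then holds for its fiber at $t=1$. The assertion on $H^i$ follows from \ref{HH} (5).
\end{proof}

\begin{corollary}\label{corZ}
Let $\chi$ lie in the closed chamber of $\theta$, and let $X_{0,S}$ be the quiver variety over a commutative ring $S$. Then $H^i(X_{0,S},L_\chi)=0$ for $i>0$. The group $H^0(X_{0,\Z},L_\chi)$ is free, and $H^0(X_{0,S},L_\chi)=H^0(X_{0,\Z},L_\chi)\otimes S$.
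\end{corollary}

\begin{proof}
The quotient $X_{0,\Z}$ is projective over the finitely generated graded ring $\Z[W]^G$ \cite{Ses}. Since the action is free, it is smooth over $\Z$ and commutes with base change. Each graded piece of $R\Gamma(X_{0,\Z},L_\chi)$ is thus a perfect complex of abelian groups that commutes with derived base change. By \ref{main}, its reduction modulo every prime is concentrated in degree zero. It is therefore a finite free group placed in degree zero.
\end{proof}

\begin{corollary}\label{corGor}
Let $k$ be any algebraically closed field, suppose that $X_0$ is nonempty, and let $A=\Gamma(X_0,\Ox)$. Then $A$ is a normal Gorenstein domain. The morphism $\pi:X_0\to\op{Spec}A$ is projective and birational, and $R^i\pi_*\Ox=R^i\pi_*\omega_{X_0}=0$ for $i>0$.
\end{corollary}

\begin{proof}
By \ref{corZ}, the Hilbert series of $A$ does not depend on $k$. Over $\mathbb C$, the variety $X_0$ is connected (\cite{CB1} \S1) and is a resolution of $\op{Spec}A$ (\cite{BL} \S2). Hence, over any $k$, the part of degree zero of $A$ is $k$ and $\dim A=\dim X_0$. So $X_0$ is connected, $A$ is a normal domain, and $\pi$ is generically finite with $\pi_*\Ox=\Ox$, hence birational.

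The symplectic form trivializes $\omega_{X_0}$, and $R\pi_*\Ox=\Ox$ by \ref{corZ}. By Grothendieck duality, the dualizing complex of $A$ is $R\pi_*\omega_{X_0}[\dim X_0]\simeq A[\dim X_0]$. Thus $A$ is Gorenstein.
\end{proof}

\end{document}
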